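\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\parskip=\medskipamount
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mes}{mes}
\def\ve{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}

\begin{document}

\title{A Quantitative Oppenheim Theorem for All Targets Simultaneously}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that almost every member of any two-parameter family of indefinite ternary quadratic forms approximates every real number infinitely often at the rate $C/|x|$, whose exponent is optimal, and we prove the analogue for generic diagonal forms of any degree. For generic ternary forms we also raise the exponent of uniform density at all large heights from $\frac12$ to $\frac{10}{11}$.
\end{abstract}
\maketitle

\section{Introduction}

By Margulis' solution \cite{M} of Oppenheim's conjecture, an irrational nondegenerate indefinite quadratic form $Q$ in $n\geq3$ variables takes a dense set of values on $\Z^n$. The quantitative problem is to decide for which $A\geq1\geq\delta$ one has
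$$
\max_{|\xi|\leq A}\ \min_{x\in\Z^n,\ 0<|x|<N}|Q(x)-\xi|<\delta.\eqno{(1.1)}
$$
A typical form has about $N^{n-2}$ values per unit interval, so the natural limit is $\delta\approx N^{2-n}$. For one target $\xi$ fixed in advance, almost every form attains this limit up to a factor $N^\ve$. But the exceptional set depends on $\xi$. When all targets are treated at once, the known results require
$$
A\delta^{-2}\leq N^{n-2-\ve},\eqno{(1.2)}
$$
and half of the exponent is lost. We show that the full exponent holds for every target at a positive proportion of the dyadic heights. For $n=3$ we also recover most of it at all heights.

Let $2\leq k<n$, and let $F_\alpha$ be a real form of degree $k$ in $n$ variables, depending smoothly on $\alpha$ in an open subset of $\R^d$. Call the family {\it regular} if each cone $F_\alpha=0$ has a real nonsingular point at which
\begin{itemize}
\item[(a)] the second fundamental form of the cone is nonzero,
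\item[(b)] the $x$-gradients of $F_\alpha,\partial_{\alpha_1}F_\alpha,\ldots,\partial_{\alpha_d}F_\alpha$ span $\R^n$.
\end{itemize}
Condition (a) holds on a dense set of nonsingular points if $F_\alpha$ has no linear factor. Hence the indefinite diagonal forms
$$
\alpha_1x_1^k+\cdots+\alpha_nx_n^k\qquad(\alpha_i\neq0)\eqno{(1.3)}
$$
make up a regular family, as do all nonsingular indefinite forms of degree $k$. So does {\it every} two-parameter family of nondegenerate indefinite ternary quadratic forms, by which we mean that $Q,\partial_{\alpha_1}Q,\partial_{\alpha_2}Q$ are linearly independent. Indeed, the last two forms are then linearly independent on the conic $Q=0$, and (b) holds wherever their Wronskian along the conic is nonzero.

\noindent
{\bf Theorem.}
{\sl
\begin{itemize}
\item[(i)] In a regular family, the following holds for all $\alpha$ outside a set of Hausdorff dimension at most $d-\frac1{50n^2}$. There is $C=C(\alpha)$ such that for every real number $\xi$ the inequality
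$$
|F_\alpha(x)-\xi|<C|x|^{k-n}\eqno{(1.4)}
$$
has infinitely many primitive solutions $x\in\Z^n$. More precisely, for all $N>N_0(\alpha)$ and all $|\xi|\leq N^\tau$, it has at least $\tau\log N$ primitive solutions with $|x|<N$, where $\tau=\tau(n)>0$.
\item[(ii)] For almost every indefinite ternary quadratic form $Q$, every $\ve>0$ and all $N>N_0(Q,\ve)$, the estimate (1.1) holds whenever
$$
A\delta^{-\frac{11}{10}}\leq N^{1-\ve}.\eqno{(1.5)}
$$
\end{itemize}}

In particular, almost every form $x_1^2+\alpha_2x_2^2-\alpha_3x_3^2$ with $\alpha_2,\alpha_3>0$ satisfies
$$
\sup_{\xi\in\R}\ \liminf_{|x|\to\infty}\ |x|\,|Q(x)-\xi|<\infty .
$$
This is an analogue of Minkowski's theorem on inhomogeneous linear approximation. The exponent in (1.4) is optimal. For the family (1.3), the Borel--Cantelli lemma shows that an extra factor $(\log|x|)^{-1-\ve}$ leaves only finitely many solutions for almost all $(\alpha,\xi)$. For independent random points, (1.4) corresponds up to the constant to the threshold in Dvoretzky's covering problem \cite{Sh}. In (ii), bounded targets are approximated within $N^{-\frac{10}{11}+\ve}$. The expected $N^{-1+\ve}$ at all heights remains open.

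The starting point is Bourgain's paper \cite{B} on the forms $x_1^2+\alpha_2x_2^2-\alpha_3x_3^2$. With $\alpha_2$ fixed, he obtained the exponent $1-\ve$ for one target and the range (1.2) from the Lindel\"of hypothesis. With both coefficients generic, he obtained the exponent $1-\ve$ at $\xi=0$ unconditionally. (A proof of the Riemann hypothesis has since been announced, see \cite{P}. It is not used here.) Schindler \cite{Sc} extended the method to higher degree. For generic forms in the full space, see \cite{G-K}, \cite{A-M}, \cite{G-G-N} for a fixed target and \cite{G-K}, \cite{K-Y} for (1.2). The question of the best simultaneous rate is raised in \cite{G-K-Y}. For individual Diophantine ternary forms, (1.1) is known with a small unspecified power of $N$ \cite{L-M-W-Y}.

The loss in (1.2) comes from summing a variance bound over $A/\delta$ targets. We need much smaller probabilities for a single target, and the next statement provides them. Write $E(r)$ for the $r$-neighborhood of a set $E$. Let $X$ be the space of unimodular lattices in $\R^3$, with its invariant probability measure, and let $Q_0(v)=v_1v_3-v_2^2$.

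\noindent
{\bf Proposition.}
{\sl
\begin{itemize}
\item[(i)] Take a regular family in which the $x$-gradients of the $\partial_{\alpha_i}F_\alpha$ alone span $\R^n$ in (b). Each parameter has a neighborhood $V_0$ and a constant $C_1$ with the following property. Let $\xi\in\R$, and let $\mathcal T\subset\{1,\ldots,T\}$ consist of integers $t$ with $2^{t/2}\geq|\xi|$. Let $E$ be the set of $\alpha\in V_0$ such that, for every $t\in\mathcal T$,
$$
|F_\alpha(x)-\xi|>C_12^{(k-n)t}\ \text{ for all primitive $x$ with }2^t\leq|x|<2^{t+1}.\eqno{(1.6)}
$$
Then, uniformly in $\xi$, $T$ and $\mathcal T$,
$$
\mes E(2^{-nT})\ll2^{-(n-2+\frac1{40n})|\mathcal T|}.\eqno{(1.7)}
$$
\item[(ii)] Let $\mathcal K\subset X$ be compact and $|\xi|\leq A$. The lattices in $\mathcal K$ containing no $v$ with $0<|v|<N$ and $|Q_0(v)-\xi|<\delta$ have measure
$$
\ll_{\mathcal K,\ve}A^9(\delta N)^{-10}N^\ve.\eqno{(1.8)}
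$$
\end{itemize}}

The proof of (i) is elementary. It uses C\'ordoba's $L^2$ argument \cite{C} and a separation of high and low frequencies, as in \cite{G-S-W}. The new point is a second moment estimate on an arbitrary set, in terms of the measures of its neighborhoods. This allows savings at different heights to be multiplied. The proof of (ii) uses decoupling for the moment curve \cite{B-D-G}, iterated with weights in the manner of the refined decoupling of \cite{G-I-O-W}. Decoupling also enters \cite{L-M-W-Y}, through the projection theorem of \cite{G-G-W}.

Let us deduce the Theorem. For (i), pass to the family $sF_\alpha$, $\frac12<s<2$. If $F_\alpha$ violates the conclusion with $\tau$, then every $sF_\alpha$ violates it with $2\tau$. So the parameter space and the exceptional set both gain one dimension, and we may assume that the Proposition applies.

Fix a small $\tau'>0$. Let $\mathcal E_T$ be the set of $\alpha\in V_0$ for which there is $|\xi|\leq2^{\tau'T}$ such that (1.6), with $C_1+1$ in place of $C_1$, fails for at most $\tau'T$ integers $t\leq T$. Round $\xi$ towards zero to a multiple $\xi'$ of $2^{(k-n)T}$. Then (1.6) holds for $\xi'$ on a set $\mathcal T\subset[2\tau'T,T]$ with $|\mathcal T|\geq(1-3\tau')T$. There are $\ll2^{(n-2+o(1))T}$ pairs $(\xi',\mathcal T)$, where $o(1)\to0$ as $\tau'\to0$. For a suitable $\tau'=\tau'(n)$, (1.7) therefore gives
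$$
\mes\mathcal E_T(2^{-nT})\ll2^{-\frac T{50n}}.
$$
Thus $\mathcal E_T$ is covered by $O(2^{ndT-\frac T{50n}})$ balls of radius $2^{-nT}$, and $\limsup\mathcal E_T$ has dimension at most $d-\frac1{50n^2}$. Every other $\alpha\in V_0$ satisfies (i) with $\tau=\tau'/2$. Countably many $V_0$ cover the family.

For (ii), let $N,A,\delta$ be powers of $2$ and sum (1.8) over $O(A/\delta)$ targets. Under (1.5) the sum is $O(N^{-9\ve})$, so the Borel--Cantelli lemma applies. Every nondegenerate indefinite ternary form is a multiple of $Q_0\circ g$ with $g\in SL_3(\R)$, and constant factors are absorbed by changing $\ve$.

\section{Proof of the Proposition (i)}

Put
$$
m=n-2,\qquad\ve_0=\frac1{20n},\qquad\beta=\frac{\ve_0}4,\qquad c=\frac1n\Big(m+\frac{\ve_0}2\Big).
$$
Since $\frac mn\geq\frac13$ and $\ve_0\leq\frac1{60}$, we have $c<1$ and
$$
(n-1)c\leq m-\tfrac14-\beta,\qquad nc<(m-\beta)(1+\ve_0).\eqno{(2.1)}
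$$

Let $\alpha^0$ be the given parameter and $x^0$ the point in (a), (b). We may assume $x^0_n>0$. Write
$$
\omega(x)=\Big(\frac{x_1}{x_n},\ldots,\frac{x_{n-1}}{x_n}\Big),\qquad G(\alpha,\omega)=F_\alpha(\omega,1).
$$
By Euler's identity, $\nabla_\omega G\neq0$ at $(\alpha^0,\omega(x^0))$, and the $n$ vectors
$$
\nabla_\alpha G,\quad\nabla_\alpha\partial_{\omega_1}G,\ \ldots,\ \nabla_\alpha\partial_{\omega_{n-1}}G\eqno{(2.2)}
$$
are linearly independent there. After relabeling, the set $G=0$ is locally a graph $\omega_1=g(\alpha,\omega_2,\ldots,\omega_{n-1})$. By (a), the Hessian of $g$ in $\omega$ is nonzero. After a unimodular integral change of $x_2,\ldots,x_{n-1}$, we may assume $\partial_{\omega_2}^2g\neq0$.

Choose a small box $\Omega$ centered at $\omega(x^0)$ and a small ball $V$ centered at $\alpha^0$, so that on $V\times\Omega$
$$
G=a(\alpha,\omega)(\omega_1-g),\qquad|a|\asymp1,\qquad|\partial^2_{\omega_2}g|\asymp1,
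$$
with $a$ smooth and $g$ taking values in the middle half of the first side of $\Omega$. Let $V_0$ be the concentric ball of half the radius.

For large $N$, let
$$
\mathcal S=\{x\in\Z^n;\ bN\leq x_n<\tfrac32bN,\ \omega(x)\in\Omega,\ \gcd(x_2,x_n)=1\}.
$$
As $\Omega$ is small, the constant $b$ can be chosen so that $N\leq|x|<2N$ on $\mathcal S$, in the original norm. Assume $|\xi|\leq N^{\frac12}$ and put
$$
f_x(\alpha)=x_n^{-k}(F_\alpha(x)-\xi)=G(\alpha,\omega(x))-\xi x_n^{-k}.
$$
The last term is independent of $\alpha$ and is $O(N^{-\frac32})$.

Fix a real smooth $\chi$ supported in $[-1,1]$, with $\int\chi=1$ and with vanishing moments of orders $1,\ldots,n-1$. Subscripts denote dilation: $\chi_\rho(t)=\rho^{-1}\chi(t/\rho)$. The first two lemmas contain all the arithmetic that we need.

\begin{lemma}
Let $\alpha\in V$ and $\rho\asymp N^{-1-\ve_0}$. For every cube $\theta\subset\R^{n-1}$ of side $\eta$, with $\rho\leq\eta\leq1$,
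$$
\#\{x\in\mathcal S;\ \omega(x)\in\theta,\ |f_x(\alpha)|\leq3\rho\}\ll\eta^{m-\frac14}\rho N^n.\eqno{(2.3)}
$$
Also
$$
N^{-n}\sum_{x\in\mathcal S}\chi_\rho(f_x(\alpha))\gg1.\eqno{(2.4)}
$$
\end{lemma}

\begin{proof}
Suppose $|h''|\asymp\lambda$ on an interval $\mathcal I$, and let $\mathcal J$ be an interval of length at most $1$. The second derivative test \cite[Theorem 2.2]{Gr-Ko} and the Erd\H os--Tur\'an inequality give van der Corput's estimate
$$
\#\{(z,y)\in\Z^2;\ y\in\mathcal I,\ z-h(y)\in\mathcal J\}=|\mathcal I||\mathcal J|+O(|\mathcal I|\lambda^{\frac13}+\lambda^{-\frac12}+1).
$$
Fix $x_3,\ldots,x_n$ and take $h(x_2)=x_ng(\alpha,x_2/x_n,\ldots,x_{n-1}/x_n)$, so that $|h''|\asymp1/N$. For each $q\mid x_n$, the estimate applied to $h(qy)$ has error $O(N^{\frac23})$. By M\"obius inversion, the number of $(x_1,x_2)$ with $x_2\in\mathcal I$, $\gcd(x_2,x_n)=1$ and $x_1-h(x_2)\in\mathcal J$ is
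$$
\frac{\varphi(x_n)}{x_n}|\mathcal I||\mathcal J|+O(N^{\frac34}).\eqno{(2.5)}
$$
Moreover $f_x=a\cdot(x_1-h(x_2))/x_n+o(\rho)$.

If $\eta\geq N^{-\frac15}$, use (2.5) with $|\mathcal I|\ll\eta N$ and $|\mathcal J|\ll\rho N$, and sum over the $O(N(\eta N)^{n-3})$ choices of $x_3,\ldots,x_n$. This gives $O(\eta^m\rho N^n)$. If $\eta<N^{-\frac15}$, we use only that $x_2,\ldots,x_n$ determine $x_1$. The count is then
$$
\ll N(\eta N+1)^m\ll N^{(m+1)\ve_0}\eta^m\rho N^n\leq\eta^{m-\frac14}\rho N^n.
$$
This proves (2.3).

Next, split the range of $x_2$ into intervals of length $\asymp N^{\frac9{10}}$. On each of them $a$ varies by $o(1)$ among the points with $|f_x|\leq\rho$. Summing (2.5) gives, uniformly for $-1\leq s<s'\leq1$,
$$
\#\{x\in\mathcal S;\ s\rho\leq f_x(\alpha)\leq s'\rho\}=(s'-s+o(1))D\rho N^n,
$$
where $D=D(\alpha,N)\asymp1$. So the left side of (2.4) is $D+o(1)$.
\end{proof}

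\begin{lemma}
For every $\eta>0$, there are $O(\eta^{n-1}N^{2n})$ pairs of distinct $x,y\in\mathcal S$ with $|\omega(x)-\omega(y)|\leq\eta$.
\end{lemma}

\begin{proof}
Fix $x_n,y_n$, with greatest common divisor $q$. The vector $(x_iy_n-y_ix_n)_{i<n}$ is divisible by $q$ and has length $O(\eta N^2)$. It is nonzero because $x,y$ are primitive. So it has $O((\eta N^2/q)^{n-1})$ possible values, and each value arises from $O(q^{n-1})$ pairs.
\end{proof}

Call a real function $\psi$ a {\it $\rho$-atom} if it is supported in $[-\rho,\rho]$, is $O(1/\rho)$, and is orthogonal to all polynomials of degree less than $n$.

\begin{lemma}
Let $\psi$ be a $\rho$-atom. Let $w\in C_c^\infty(V)$ have derivatives of order $i\leq n$ bounded by $O(r^{-i})$, where $r\leq1$. For $x,y\in\mathcal S$ put
$$
P(x,y)=\Big|\int\psi(f_x)\psi(f_y)\,w\,d\alpha\Big|,\qquad\eta=|\omega(x)-\omega(y)|.
$$
Then $P(x,x)\ll1/\rho$, and for $x\neq y$
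$$
P(x,y)\ll\eta^{-1}(1+\eta r/\rho)^{-n}.\eqno{(2.6)}
$$
Suppose also that $\supp w\subset E(r'/2)$, where $E\subset V_0$ and $r'$ is small. If $\rho\leq\rho'\leq2\eta r'$, then
$$
P(x,y)\ll(1+\eta r/\rho)^{-n}\rho'^{-2}\mes[\alpha\in E(r');\ |f_x|,|f_y|\leq\rho'].\eqno{(2.7)}
$$
If $\rho\leq\rho'\leq r'$, then
$$
P(x,x)\ll(\rho\rho')^{-1}\mes[\alpha\in E(r');\ |f_x|\leq\rho'].\eqno{(2.8)}
$$
\end{lemma}

\begin{proof}
Let $x\neq y$, and put $u_1=f_x$ and $u_2=(f_y-f_x)/\eta$. Since $V$ and $\Omega$ are small, their gradients are close to the values of $\nabla_\alpha G$ and $\nabla_\alpha(e\cdot\nabla_\omega G)$ at the base point, where $e=(\omega(y)-\omega(x))/\eta$. By the independence of (2.2), we can add linear functions $u_3,\ldots,u_d$ to get bi-Lipschitz coordinates on $V$. The derivatives of this map and its inverse are bounded uniformly in $x,y$.

Fix $u_3,\ldots,u_d$. The integrand is $\psi(u_1)\psi(u_1+\eta u_2)$ times an amplitude with the same derivative bounds as $w$. It is supported in the parallelogram
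$$
\Pi_\rho=\{|u_1|\leq\rho,\ |u_1+\eta u_2|\leq\rho\},
$$
of area $4\rho^2/\eta$. For fixed $u_1$, the variable $u_2$ ranges over an interval of length $2\rho/\eta$. We may subtract from the amplitude its Taylor polynomial in $u_2$ of degree $n-1$. Hence the integral over $(u_1,u_2)$ is $O(\eta^{-1}(1+\eta r/\rho)^{-n})$, which gives (2.6).

This planar integral vanishes unless $\Pi_\rho$ contains a point $z$ of $\supp w$. In that case, contract $\Pi_{\rho'}$ about $z$ by a small constant factor. Since $\Pi_{\rho'}$ has diameter $O(r')$, the result lies in $\Pi_{\rho'}\cap E(r')$. So this intersection has area $\gg\rho'^2/\eta$, and integration in $u_3,\ldots,u_d$ gives (2.7).

For $x=y$, use $u_1=f_x$ and $d-1$ linear coordinates. The integral in $u_1$ is $O(1/\rho)$. When it is nonzero, the line meets $E(r')\cap\{|u_1|\leq\rho'\}$ in a set of length $\gg\rho'$.
\end{proof}

We now introduce the scales. Let $l\geq3$ be a large integer, to be fixed later. Until then, implied constants are independent of $l$, and $N$ is large in terms of $l$. Put
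$$
M=2^{ml},\qquad\rho_j=2^{mj}MN^{-n},\qquad r_j=2^j\rho_j=2^{(n-1)j}\rho_0.
$$
Choose $J$ with $2^J\asymp N^{1+\ve_0}$, and let $I$ be the largest integer with $\rho_I\leq2^{-J}$. Since $(n-1)\ve_0<1$, we have $r_J\to0$. Hence $J<I\ll\log N$, and Lemma 1 applies with $\rho=\rho_I$.

Let $E\subset V_0$ be arbitrary. Let $\mathcal D_j$ be the set of dyadic cubes of side $2^{-j}$. For $0\leq j\leq J$ and $\theta\in\mathcal D_j$, define
$$
W_\theta(\alpha)=\#\{x\in\mathcal S;\ \omega(x)\in\theta,\ |f_x(\alpha)|\leq\rho_j\}.
$$
If $W_\theta(\alpha)\neq0$, then $\theta$ lies within $O(2^{-j})$ of the graph of $g$. For each $\alpha$ there are $O(2^{mj})$ such cubes. The scales are chosen so that each of them is expected to have $W_\theta$ of order $M$. Put
$$
B_j=(\rho_jN^n)^{-2}\int_{E(r_j)}\sum_{\theta\in\mathcal D_j}W_\theta^2\,d\alpha,\qquad e_j=2^{-(m-\frac14)j}\mes E(r_j),
$$
and
$$
\mathcal B=\max_{0\leq j\leq J}2^{\beta j}(B_j+e_j).
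$$

\begin{lemma}
Let $0\leq i<I$ and let $\psi$ be a $3\rho_{i+1}$-atom. For any partition of $\mathcal S$ into subsets $\mathcal S'$,
$$
\sum_{\mathcal S'}\int_{E(r_{\min(i,J)})}\Big|N^{-n}\sum_{x\in\mathcal S'}\psi(f_x)\Big|^2d\alpha\ll2^{-\beta(i+l)}\mathcal B+2^{-mJ}.\eqno{(2.9)}
$$
\end{lemma}

\begin{proof}
If $w\geq0$ equals $1$ on the domain of integration, the left side is at most $N^{-2n}\sum_{x,y}P(x,y)$. Put $p=i+l$.

If $p>J$, take a fixed cutoff $w$ and $r=1$. By (2.6) and Lemma 2, the sum is $\ll(\rho_iN^n)^{-1}+\rho_i^m$. Both terms are at most $2^{-mJ}$.

Now let $p\leq J$ and $r=2^p\rho_i=2^lr_i\leq r_p$. Take for $w$ the indicator of $E(r/4)$ mollified at scale $r/8$. We distinguish four kinds of pairs.

{\it Pairs with $0<\eta\leq2^{-J-1}$.} By (2.6) and Lemma 2, they contribute $O(2^{-mJ})$.

{\it Pairs with $2^{-j-1}<\eta\leq2^{-j}$, where $p\leq j\leq J$.} Apply (2.7) with $\rho'=\rho_j$ and $r'=r_j$. The points $\omega(x),\omega(y)$ lie in equal or adjacent cubes of $\mathcal D_j$, so the contribution is $O(B_j)$.

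{\it Pairs with $2^{-j-1}<\eta\leq2^{-j}$, where $j<p$.} Apply (2.7) with $\rho'=\rho_p$ and $r'=r_p$. The first factor in (2.7) is $O(2^{-n(p-j)})$. For each $\alpha$, the number of these pairs with $|f_x|,|f_y|\leq\rho_p$ is
$$
\ll2^{(n-1)(p-j)}\sum_{\theta\in\mathcal D_p}W_\theta^2 .
$$
Summing over $j$ gives $O(B_p)$.

{\it Pairs with $x=y$.} By (2.8) with $\rho'=\rho_p$ and $r'=r_p$, they contribute
$$
\ll M(\rho_pN^n)^{-2}\int_{E(r_p)}\sum_{\theta\in\mathcal D_p}W_\theta\,d\alpha .
$$
Use $MW_\theta\leq M^2+W_\theta^2$ on the $O(2^{mp})$ cubes with $W_\theta\neq0$. Since $\rho_pN^n=2^{mp}M$, the result is $O(e_p+B_p)$.

The total is $\ll\sum_{p\leq j\leq J}(B_j+e_j)+2^{-mJ}$, and (2.9) follows.
\end{proof}

The factor $2^{-\beta l}$ in (2.9) allows us to bound $\mathcal B$ in terms of itself. Fix a smooth $\phi$ with $1_{[-1,1]}\leq\phi\leq1_{[-2,2]}$. For $j\leq J$, write
$$
\phi_{\rho_j}=\phi_{\rho_j}*\chi_{\rho_I}+\sum_{i=j}^{I-1}\psi_i,
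$$
where
$$
\psi_j=\phi_{\rho_j}-\phi_{\rho_j}*\chi_{\rho_{j+1}},\qquad\psi_i=\phi_{\rho_j}*(\chi_{\rho_i}-\chi_{\rho_{i+1}})\quad(i>j).
$$
Each $\psi_i$ is a $3\rho_{i+1}$-atom. Insert this decomposition in
$$
(\rho_jN^n)^{-1}W_\theta\leq N^{-n}\sum_{x\in\mathcal S,\ \omega(x)\in\theta}\phi_{\rho_j}(f_x).
$$
The function $\phi_{\rho_j}*\chi_{\rho_I}$ is $O(1/\rho_I)$ and is supported in $[-3\rho_I,3\rho_I]$. By (2.3), its contribution is $O(2^{-(m-\frac14)j})$ for each $\theta$, and the absolute values of these contributions sum to $O(1)$. The sum of their squares therefore has integral $O(e_j)$ over $E(r_j)$. For the atoms, use Lemma 4 and the triangle inequality in $L^2(E(r_j);\ell^2(\mathcal D_j))$. We obtain
$$
B_j\ll e_j+2^{-\beta(j+l)}\mathcal B+2^{-mJ}(\log N)^2.
$$
Multiply by $2^{\beta j}$ and take the maximum. Since $\mathcal B$ is finite, for large $l$ this gives
$$
\mathcal B\ll\max_{0\leq j\leq J}2^{\beta j}e_j+2^{-(m-\beta)J}(\log N)^2.\eqno{(2.10)}
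$$

Now let $E$ be the set in the Proposition, and let $N=2^t$ with $t\in\mathcal T$ large. Take $C_1$ to be a large multiple of $M$. The $f_x$ are uniformly Lipschitz, so (1.6) implies $|f_x|>\rho_0$ on $E(\rho_0)$ for all $x\in\mathcal S$. Thus $\chi_{\rho_0}(f_x)=0$ there, and (2.4) gives
$$
1\ll\sum_{i=0}^{I-1}N^{-n}\sum_{x\in\mathcal S}(\chi_{\rho_{i+1}}-\chi_{\rho_i})(f_x)\quad\text{on }E(\rho_0).
$$
The kernels are again atoms, and $r_0=\rho_0$. By Lemma 4,
$$
\mes E(\rho_0)\ll2^{-\beta l}\mathcal B+2^{-mJ}(\log N)^2.
$$
Put $\Phi(r)=r^{-c}\mes E(r)$. By (2.1), we have $2^{\beta j}e_j\leq\rho_0^c\,\Phi(r_j)$, and the last term of (2.10) is $o(\rho_0^c)$. We now fix $l$ large enough to conclude that
$$
\Phi(M2^{-nt})\leq2^{-n-1}\sup_{M2^{-nt}\leq r\leq1}\Phi(r)+1\qquad(t\in\mathcal T,\ t\geq t_0).\eqno{(2.11)}
$$
Here $t_0$ is independent of $\xi$ and $E$.

It remains to iterate (2.11). Let $U_t$ be the larger of $2^{n+1}$ and the supremum in (2.11). Then $U_{t_0}\ll1$. Since $E(r)$ increases with $r$,
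$$
U_{t+1}\leq\max\big(U_t,\ 2^{nc}\,\Phi(M2^{-nt})\big).
$$
So $U_{t+1}\leq2^{nc}U_t$ always, and $U_{t+1}\leq U_t$ for $t\in\mathcal T$ by (2.11). For $T\geq t_0$ we get $U_T\ll2^{nc(T-|\mathcal T|)}$, whence
$$
\mes E(M2^{-nT})\ll2^{-nc|\mathcal T|}.
$$
As $nc=n-2+\frac1{40n}$, this proves (1.7). The case $T<t_0$ is trivial.

\section{A Weighted Mean Value Estimate}

The notation of this section and the next is independent of \S2. Fix a small $\ve>0$. Let $K\asymp N^\ve$ be a power of $2$ and put $\sigma=K^4$. A quantity is {\it negligible} if it is $O(N^{-C})$ for every fixed $C$.

We use the following theorem of \cite{B-D-G}, in the form given in \cite[Theorem 1.2 and Lemma 3.6]{G-L-Y-Z}. Let $\Gamma(s)=(s,s^2,s^3,s^4)$. If $H_0,\ldots,H_{K-1}$ are functions on $\R^4$, and $\widehat H_j$ is supported in the box $\Gamma(j/K)+\sum_{i=1}^4O(K^{-i})\Gamma^{(i)}(j/K)$, then
$$
\Big\Vert\sum_jH_j\Big\Vert_{20}^{20}\ll_\ve K^\ve\Big(\sum_j\Vert H_j\Vert_{20}^2\Big)^{10}.\eqno{(3.1)}
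$$

Define $h_{\lambda,j}\in SO(Q_0)$ by
$$
h_{\lambda,j}^{-1}(1,s,s^2)=\lambda(1,s',s'^2),\qquad s'=\frac{s+j}\lambda.
$$
For a function $f$ on $X$ and an integer $\lambda\geq1$, put
$$
T_\lambda f(L)=\sum_{j=0}^{\lambda-1}f(h_{\lambda,j}L).
$$
Then $T_{K\lambda}=T_KT_\lambda$, and $\Vert h_{\lambda,j}^{-1}\Vert\ll\lambda$ for $0\leq j<\lambda$.

Let $\mathfrak r$ be the space of traceless matrices that are self-adjoint for the bilinear form $\langle\,,\rangle$ of $Q_0$. For $Z\in\mathfrak r$ write
$$
R_Z(v)=2\langle Zv,v\rangle,\qquad Z(s)=R_Z(1,s,s^2)=\sum_{i=0}^4Z_is^i,\qquad\Vert Z\Vert=\sum_i|Z_i|.
$$
The $Z_i$ are coordinates on $\mathfrak r$. Conjugation by $h_{\lambda,j}$ replaces $Z(s)$ by $\lambda^2Z(\frac{s+j}\lambda)$. For $0\leq j<\lambda$ it therefore multiplies norms by at most $\lambda^2$.

Say that $f$ {\it has frequency} $\Lambda\in\R\setminus\{0\}$ if for each $L\in X$ there is a function $H_L$ on $\mathfrak r$, bounded by $N^{O(1)}$, with the following two properties, uniformly in $L$. First, $f(e^ZL)-H_L(Z)$ is negligible for $\Vert Z\Vert\leq\sigma^2/|\Lambda|$. Second, $\widehat H_L$ is supported where
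$$
\omega_0=\Lambda(1+O(\sigma^{-1})),\qquad|\omega_i|\leq|\omega_0|\quad(1\leq i\leq4).
$$

\begin{lemma}
Let $f$ have frequency $\Lambda$, with $|\Lambda|\geq\sigma^4$. Let $\mu,\mu^*\geq N^{-O(1)}$ be bounded functions on $X$ such that $\mu(gL)\leq\mu^*(L)$ whenever $g\in SL_3(\R)$ and $\Vert g-1\Vert\leq\sigma^3/|\Lambda|$. If $\lambda\leq N$ is a power of $K$, then up to a negligible error
$$
\int_X\frac{|T_\lambda f|^{20}}{(T_\lambda\mu^*)^9}\ll N^\ve\lambda\int_X\frac{|f|^{20}}{\mu^9}.\eqno{(3.2)}
$$
\end{lemma}

\begin{proof}
We have $f(he^ZL)=f(e^{hZh^{-1}}hL)$. For $h=h_{\lambda,j}$, this substitution turns a frequency $\omega$ into
$$
\omega'=\lambda^2\sum_{i=0}^4\frac{\omega_i}{i!\,\lambda^i}\,\gamma^{(i)}(j/\lambda),\qquad\gamma=(1,\Gamma).\eqno{(3.3)}
$$
Here $\omega'_0=\lambda^2\omega_0$ and $|\omega'_i|\leq(\frac{j+1}\lambda)^i|\omega_0'|$. Hence $T_\lambda f$ has frequency $\lambda^2\Lambda$.

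Put $\mu_0=\mu$ and $\mu_{i+1}(L)=\sup\{\mu_i(e^ZL);\ \Vert Z\Vert\leq\sigma^2/|\Lambda|\}$. For $\lambda=K^a$ let
$$
Y_a=\int_X|T_\lambda f|^{20}(T_\lambda\mu_{2a})^{-9}.
$$
Since $a=O(1/\ve)$, we have $\mu_{2a}\leq\mu^*$ for large $N$. So it suffices to prove $Y_{a+1}\ll K^{1+\ve}Y_a$, up to a negligible error.

Fix $L$ and put $\Lambda'=K^2\lambda^2\Lambda$ and $h_j=h_{K,j}$. On the ball $\Vert Z\Vert\leq\sigma^2/|\Lambda'|$, the function $T_\lambda f(h_je^ZL)$ agrees up to a negligible error with a function $H_j$. By (3.3), the last four coordinates of the frequencies of $H_j$ lie in $\Lambda'$ times the $j$-th box in (3.1). This remains true after multiplication by $\Psi(\Lambda'Z/\sigma)$, where $\Psi$ is a fixed nonzero Schwartz function with compactly supported Fourier transform.

Apply (3.1) for fixed $Z_0$, and integrate in $Z_0$ using Minkowski's inequality. The part outside the ball is negligible. Let $\nu$ be the probability measure on the ball with density proportional to $|\Psi(\Lambda'Z/\sigma)|^{20}$, and put
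$$
b_j=\int|T_\lambda f(h_je^ZL)|^{20}d\nu,\qquad m_j=T_\lambda\mu_{2a+1}(h_jL).
$$
With H\"older's inequality we obtain, up to a negligible error,
$$
\int|T_{K\lambda}f(e^ZL)|^{20}d\nu\ll K^\ve\Big(\sum_jb_j^{\frac1{10}}\Big)^{10}\leq K^\ve\Big(\sum_jm_j\Big)^9\sum_j\frac{b_j}{m_j^9}.
$$
For every $Z$ in the ball,
$$
\sum_jm_j\leq T_{K\lambda}\mu_{2a+2}(e^ZL),\qquad m_j\geq T_\lambda\mu_{2a}(h_je^ZL).
$$
Divide by $(\sum m_j)^9$, insert these inequalities and integrate over $L$. By invariance of the measure, each of the $K$ terms on the right contributes at most $Y_a$.
\end{proof}

We shall also need a crude pointwise bound.

\begin{lemma}
For $L$ in a compact subset of $X$, $R\geq1$ and $\Delta>0$,
$$
\#\{v\in L;\ |v|\leq R,\ |Q_0(v)-\xi|\leq\Delta\}\ll R\Delta+R^{\frac95}.\eqno{(3.4)}
$$
\end{lemma}

\begin{proof}
By monotonicity we may assume $\Delta\geq R^{\frac45}$. With $e(u)=e^{2\pi iu}$, Poisson summation gives
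$$
\Theta(t)=\sum_{v\in L}e^{-\pi|v|^2/R^2}e(tQ_0(v))\ll(R^{-2}+|t|)^{-\frac32}(1+|t|R)^3.
$$
Using a Fej\'er kernel, the count is $\ll\Delta\int_{|t|\leq1/\Delta}|\Theta(t)|\,dt\ll\Delta(R+R^3\Delta^{-\frac52})$.
\end{proof}

\section{Proof of the Proposition (ii)}

We may assume $A^9\leq(\delta N)^{10}$. Put $B=\sigma^5A^{\frac12}$ and $v_0=(\sigma B,0,0)$. Let $\lambda$ be the largest power of $K$ with $\lambda\sigma^2B\leq N$. We write $Y\lessapprox Y'$ for $Y\ll\sigma^CY'$ with an absolute constant $C$.

Take nonnegative cutoffs $\chi\in C_c^\infty(X)$, $w\in C_c^\infty(\R^3)$ and $\phi\in C_c^\infty(\R)$. For a function $\psi$ on $\R$, define
$$
S[\psi](L)=\chi(L)\sum_{v\in L}w\Big(\frac{v-v_0}B\Big)\psi(Q_0(v)-\xi).
$$
With $\phi_\Delta(u)=\Delta^{-1}\phi(u/\Delta)$, put
$$
\mathcal I=\int w\Big(\frac{v-v_0}B\Big)\phi_\Delta(Q_0(v)-\xi)\,dv.
$$
Since $Q_0(v_0+Bu)=\sigma B^2u_3+B^2Q_0(u)$, we always have $\mathcal I\ll B/\sigma$. If $\Delta\leq1$, $w(0)>0$ and $\phi\neq0$, then also $\mathcal I\gg B/\sigma$.

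\begin{lemma}
For any such cutoffs and any $\delta\leq\Delta\leq N^2$,
$$
T_\lambda S[\phi_\Delta]=\mathcal I\,T_\lambda\chi+O(\lambda B\sigma^{-2})\eqno{(4.1)}
$$
outside a subset of $X$ of measure $\lessapprox A^9(\delta N)^{-10}$.
\end{lemma}

\begin{proof}
Decompose $\widehat\phi(\Delta t)$ by a smooth partition of unity in $t$.

On the part $|t|\ll(\sigma^2B)^{-1}$, the phase $tQ_0(v)$ has gradient $O(1/\sigma)$. Apply Poisson summation. Since $L$ lies in the compact set $\supp\chi$, integration by parts shows that the nonzero dual vectors are negligible. The integral of $w(\frac{v-v_0}B)e(tQ_0(v))$ is negligible for $|t|>B^{-2}$. So this part contributes $\mathcal I\chi$ to $S[\phi_\Delta]$, up to a negligible error.

The range $|t|\geq\sigma/\Delta$ is negligible. This already proves (4.1) everywhere if $\Delta\geq\sigma^3B$. We prove the lemma for $\Delta\geq\sigma^{3-a}B$, and all cutoffs, by induction on $a$. There are $O(1/\ve)$ steps.

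Split the remaining range into $O(\sigma\log N)$ pieces. Each is supported where $t=\pm\tau(1+O(\sigma^{-1}))$, for one choice of sign and some $(\sigma^2B)^{-1}\leq\tau\leq\sigma/\Delta$. The corresponding kernel satisfies
$$
\psi(u)\ll_C\tau(1+\tau|u|/\sigma)^{-C}\quad\text{for every }C.\eqno{(4.2)}
$$
Put $f=S[\psi]$ and $\Lambda=\pm\tau\sigma^2B^2$, so that $|\Lambda|\geq B\geq\sigma^5$.

We check that $f$ has frequency $\Lambda$. Write
$$
f(e^ZL)=\sum_{v\in L}\int\widehat\psi(t)\,e\big(t(Q_0(v)-\xi)\big)\,e(tR_Z(v))\,a_{v,t}(Z)\,dt,
$$
where
$$
a_{v,t}(Z)=\chi(e^ZL)\,w\Big(\frac{e^Zv-v_0}B\Big)\,e\big(t(Q_0(e^Zv)-Q_0(v)-R_Z(v))\big).
$$
Multiply $a_{v,t}$ by a smooth cutoff at scale $|\Lambda|^{-\frac12}$, equal to $1$ for $\Vert Z\Vert\leq|\Lambda|^{-\frac12}$. Only vectors $v=v_0+O(B)$ then occur. The phase in $a_{v,t}$ vanishes to second order at $Z=0$, and $|t||v|^2\asymp|\Lambda|$. So the derivatives of order $i$ of the amplitude are $O(|\Lambda|^{i/2})$. With negligible error, we may truncate its Fourier transform to $|\omega|\leq\sigma|\Lambda|^{\frac12}\leq|\Lambda|/\sigma$. Finally, the functional $Z\mapsto tR_Z(v)$ is $\Lambda((1,0,0,0,0)+O(\sigma^{-1}))$, as required.

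Next, define the weight
$$
\mu(L)=\frac B\tau+1_{\supp\chi}(L)\,\#\Big\{v\in L;\ \frac{v-v_0}B\in\supp w,\ |Q_0(v)-\xi|\leq\frac{\sigma^2}\tau\Big\}.
$$
By (4.2), Siegel's mean value formula and Lemma 6, respectively,
$$
|f|\ll\tau\mu,\qquad\int_X\mu\lessapprox\frac B\tau,\qquad\sup\mu\lessapprox\frac B\tau+B^{\frac95}.\eqno{(4.3)}
$$
If $\Vert g-1\Vert\leq\sigma^3/|\Lambda|$, then $g$ moves each relevant $v$ by $O(\sigma^4)$ and changes $Q_0(v)$ by $O(\sigma^3/\tau)$. In Lemma 5 we may therefore take
$$
\mu^*=\frac B\tau+\Delta'S'[\phi'_{\Delta'}].
$$
Here $\Delta'\asymp\sigma^4/\tau$ is a power of $2$, and $S'$, $\phi'$ are formed with fixed larger cutoffs. Since $\Delta'\geq\sigma\Delta$, the induction hypothesis gives
$$
T_\lambda\mu^*\lessapprox\lambda B/\tau\eqno{(4.4)}
$$
outside an admissible set.

By Lemma 5, Chebyshev's inequality and (4.3), the set where (4.4) holds and $|T_\lambda f|>\lambda B\sigma^{-4}$ has measure
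$$
\lessapprox(\lambda B)^{-20}\Big(\frac{\lambda B}\tau\Big)^9\lambda\tau^{20}\int_X\mu^{11}\lessapprox\Big(\frac{B+\tau B^{\frac95}}{\lambda B}\Big)^{10}\lessapprox A^9(\delta N)^{-10}.
$$
The last step uses $\tau\leq\sigma/\delta$ and $N\lessapprox\lambda B$. Summing over the pieces gives (4.1). Each step invokes the induction hypothesis for only $O(\log N)$ values of $\Delta'$. So the induction costs a factor $(\log N)^{O(1/\ve)}\ll\sigma$ in total, and the exponent implicit in $\lessapprox$ remains absolute.
\end{proof}

It remains to choose $\chi$ so that the main term is large. Let $L\in\mathcal K$ and consider the path $h_{\lambda,\lambda r}L$, $0\leq r\leq1$. The matrix is polynomial in $r$ of degree $2$, and the last coordinate of $h_{\lambda,\lambda r}v$ is $\lambda(v_3-2rv_2+r^2v_1)$. So the length of each nonzero $v\in L$ has supremum $\gg1$ along the path. The same holds for covolumes of rank two subgroups, because $\bigwedge^2\R^3\cong\R^3$ as an $SO(Q_0)$-module.

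Under these conditions, the nondivergence theorem \cite[Theorem 5.2]{K-M} shows that the set of $r$ for which the lattice has a nonzero vector shorter than $y$ has measure $O(y^{\frac12})$, uniformly in $\lambda$ and $L$. Also $h_{\lambda,\lambda r}$ differs from $h_{\lambda,\lfloor\lambda r\rfloor}$ by a bounded left factor. By Mahler's criterion, there is a fixed $\chi$ with $T_\lambda\chi\geq\lambda/2$ on $\mathcal K$.

Take this $\chi$, a cutoff $w$ with $w(0)>0$, a nonzero $\phi$ supported in $(-1,1)$, and $\Delta=\delta$. For $L\in\mathcal K$ outside the exceptional set, (4.1) is positive. Hence some $h_{\lambda,j}L$ contains a vector $v=v_0+O(B)$ with $|Q_0(v)-\xi|<\delta$. The vector $h_{\lambda,j}^{-1}v\in L$ is nonzero, gives the same value of $Q_0$, and has length $O(\lambda\sigma B)<N$. As $\ve$ is arbitrary, (1.8) follows.

\section{Further comment: One-parameter families}

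The exponent $10$ in (1.8) is sharp for fixed $A$ and small fixed $\delta$. Indeed, the forms $Q_0\circ g$ make up a five-dimensional manifold. Those within a small multiple of $N^{-2}$ of the integral form $Q_0$ take no value in $[\frac14,\frac34]$ for $|x|<N$.

The same perturbation argument turns (1.8) into a bound for the dimension of the exceptional set. If $Q$ violates (1.1) with $A=1$, then all forms within a small multiple of $\delta N^{-2}$ of $Q$ violate it with $\delta/2$. By (1.8), the latter forms have measure $\ll\delta^{-11}N^{-10+\ve}$ in any compact set. So the former are covered by $O(\delta^{-16}N^\ve)$ balls of radius $\delta N^{-2}$.

Taking $N$ dyadic, we conclude that the forms of given determinant which violate (1.1) with $A=1$ and $\delta=N^{-\kappa}$, for arbitrarily large $N$, have Hausdorff dimension at most
$$
\frac{16\kappa}{2+\kappa}.\eqno{(5.1)}
$$
In particular, on every smooth curve of such forms, almost every member satisfies (1.1) with $A=1$ and any $\kappa<\frac2{15}$. We do not know whether part (i) of the Theorem holds on curves, such as Bourgain's with $\alpha_2$ fixed. Lemma 3 needs two independent directions in the parameter space, apart from scaling.

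\end{document}
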